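\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Lehmer's Problem for Free Groups Is Equivalent to the Classical One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
L\"uck extended \textit{Lehmer's problem} to Fuglede--Kadison determinants over an arbitrary group. We show that for a free group his problem is equivalent to the classical one: if a square matrix over the integral group ring is injective on $\ell^2$ and has determinant at most $1.001$, then that determinant is the Mahler measure of an integer polynomial in one variable. We also classify the matrices of determinant one. One step of the proof resembles the addition theorem for the \textit{$f$-invariant}.
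\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Mahler measure $M(p)$ of a nonzero Laurent polynomial $p$ is the geometric mean of $|p|$ over the unit torus. Lehmer \cite{Le33} asked whether
\[
L=\inf\{M(p):\ p\in\Z[z],\ M(p)>1\}
\]
exceeds $1$. The best known upper bound is still his, $L\le1.17628\ldots$. By work of Boyd \cite{Boy81} and Lawton \cite{La83}, commuting variables add nothing to this question.

\begin{thm}[Lehmer's problem for free abelian groups]\label{thm:abelian}
For every $r\ge1$, the infimum of the Mahler measures greater than $1$ of elements of $\Z[\Z^r]$ equals $L$.
\end{thm}

Over a noncommutative group $\Gamma$ the Mahler measure is replaced by the Fuglede--Kadison determinant $\Delta$. Its logarithm is the entropy of the associated algebraic action; this is due to Lind, Schmidt and Ward \cite{LSW90} for $\Z^r$ and to Hayes \cite{Ha16} for sofic groups. L\"uck \cite{Lu22} defined the Lehmer constants of $\Gamma$ as infima of determinants greater than $1$, and asked for which groups they exceed $1$.

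Free groups behave differently from free abelian groups. Ben Aribi \cite{BA22} showed that $\Delta(1+a+b)=2/\sqrt3=1.1547\ldots$ when $a,b$ are free generators, which is smaller than Lehmer's number. This left open whether determinants over a free group accumulate at $1$, even if one grants that $L>1$. The only general lower bound we know of is $\Delta\ge1$ \cite{ES05}.

We prove that free groups produce no new determinants near $1$. The main result, Theorem \ref{thm:main}, says that a matrix of determinant at most $1.001$ can be put in block triangular form with each diagonal block defined over a cyclic subgroup. The bound is independent of the rank of the group, the size of the matrix and the lengths of the words in it. Hence Lehmer's problem has the same answer for every nontrivial free group as for $\Z$. We do not solve the classical problem, which is the rank one case. Results of a similar shape are Smyth's gap for nonreciprocal polynomials \cite{Sm71} and Breuillard's height gap for linear groups that are not virtually solvable \cite{Br11}.

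One step of the proof resembles Bowen and Gutman's addition theorem \cite{BG14} for the $f$-invariant of \cite{Bow10}. They evaluate the entropy functional $F$ on partitions into cosets of open subgroups. Translations permute such cosets, so the cocycle of an extension has no effect and the invariant adds along invariant subgroups. We use a version of $F$ at the archimedean place. A Gaussian vector takes the place of a coset partition, and the logarithm of a covolume takes the place of the logarithm of an index. The resulting invariant again ignores cocycles, so it satisfies an addition formula (Lemma \ref{lem:add}). This formula holds even for real subsystems, which do not correspond to closed subgroups, and we need it in that generality.

We also use the canonical filtration of a Euclidean lattice \cite{St76,Gr84}, stability in the sense of King \cite{Ki94}, the Bethe formula for a Gaussian field on a tree, and state splitting from symbolic dynamics. A variational formula related to Proposition \ref{prop:metric} was proved for semicircular elements by Mai and Speicher \cite{MS24}.

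\subsection*{Organization}
The main theorem and its corollaries are stated in \S\ref{sec:det}. In \S\ref{sec:systems} we replace matrices by systems of lattices and reduce to Theorem \ref{thm:stable}. Metrics on these systems are studied in \S\ref{sec:metrics}. The key estimate is in \S\ref{sec:key}, and \S\ref{sec:proof} finishes the proof. Examples are given in \S\ref{sec:examples}.

\section{The Fuglede--Kadison determinant}\label{sec:det}

Throughout, $\Gamma$ is a nontrivial free group. A matrix $A\in M_n(\Z\Gamma)$ acts on $\ell^2(\Gamma)^n$ by right multiplication. Call $A$ \emph{regular} if this operator is injective. Every nonzero element of $\Z\Gamma$ is regular \cite{Li93}. For regular $A$ put
\[
\Delta(A)=\lim_{\varepsilon\downarrow0}\exp\Big(\tfrac12\Tr\log(\varepsilon+AA^*)\Big),
\]
where $\Tr$ is the sum of the $n$ diagonal coefficients at the identity of $\Gamma$. We use the following facts from \cite[Chapters 1 and 3]{Lu02}.
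\begin{enumerate}
\item[(D1)] If a bounded equivariant operator $\ell^2(\Gamma)^m\to\ell^2(\Gamma)^n$ is injective then $m\le n$. When $m=n$, injectivity is equivalent to having dense range.
\item[(D2)] $\Delta$ is multiplicative on regular matrices, and $\Delta(A^*)=\Delta(A)$. A block triangular matrix with square diagonal blocks is regular if and only if those blocks are, and then its determinant is the product of theirs.
\item[(D3)] If $A$ has entries in $\Z[w^{\pm1}]$ with $w\ne1$, then $\Delta(A)$ is the Mahler measure of the ordinary determinant of $A$.
\end{enumerate}

\emph{Equivalence} of square matrices is the equivalence relation generated by $A\mapsto A\oplus1$ and by multiplication, on either side, by unitriangular matrices, by elements of $\GL_n(\Z)$, and by diagonal matrices with entries in $\Gamma$. It preserves regularity, $\Delta$ and the cokernel. A \emph{cyclic block} is a matrix $1-gw$ with $g\in\GL_k(\Z)$ and $w\in\Gamma\setminus\{1\}$. By (D3), its determinant is $M(\det(1-gz))$.

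\begin{thm}\label{thm:main}
Let $A$ be a regular matrix over $\Z\Gamma$ with $\Delta(A)\le1.001$. Then $A$ is equivalent to a block triangular matrix in which every diagonal block is either $1$ or a cyclic block. In particular, $\Delta(A)$ is the Mahler measure of an integer polynomial in one variable.
\end{thm}

Following \cite{Lu22}, let $\Lambda^w(\Gamma)$ be the infimum of the numbers $\Delta(A)>1$ over all regular matrices. Let $\Lambda_1^w(\Gamma)$ be the same infimum over $1\times1$ matrices.

\begin{cor}\label{cor:lehmer}
We have $\min(1.001,L)\le\Lambda^w(\Gamma)\le\Lambda_1^w(\Gamma)\le L$. So each of $\Lambda^w(\Gamma)$ and $\Lambda_1^w(\Gamma)$ exceeds $1$ if and only if $L>1$.
\end{cor}

\begin{proof}
The first inequality is Theorem \ref{thm:main} and the last is (D3).
\end{proof}

Combining the theorem with Kronecker's theorem gives the following.

\begin{cor}\label{cor:kronecker}
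A regular matrix has determinant $1$ if and only if it is equivalent to a block triangular matrix whose diagonal blocks are $1$ or cyclic blocks $1-gw$ in which every eigenvalue of $g$ is a root of unity.
\end{cor}

\begin{remark}
We have not tried to optimize $1.001$. L\"uck also considers rectangular and non-injective matrices, which we do not treat.
\end{remark}

\section{Systems of lattices}\label{sec:systems}

A \emph{lattice} is a finitely generated free abelian group. A subgroup is \emph{saturated} if the quotient is torsion free. Graphs are finite unless stated otherwise, and each edge $e$ has a tail $e^-$ and a head $e^+$.

\begin{defn}
A \emph{system} $S$ on a graph $\cG$ consists of a lattice $P_v$ for each vertex, a lattice $E_e$ for each edge, and homomorphisms $\iota_e^\pm:E_e\to P_{e^\pm}$. Its \emph{excess} is
\[
\ex(S)=\sum_v\rk P_v-\sum_e\rk E_e .
\]
A \emph{subsystem} is a family of saturated subgroups preserved by the maps $\iota_e^\pm$. A nonzero system $S$ is \emph{stable} if $\ex(S)=0$ and every subsystem other than $0$ and $S$ has positive excess. The same definitions apply to finite-dimensional real vector spaces and their subspaces.
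\end{defn}

Suppose each edge has a label $\gamma_e\in\Gamma$. Let $\tilde\cG$ be the graph with vertices $(g,v)$, $g\in\Gamma$, and with an edge from $(g,e^-)$ to $(g\gamma_e,e^+)$ for all $g$ and $e$. The labelling is \emph{faithful} if $\tilde\cG$ is a forest. The \emph{boundary} of $S$ is the map
\[
\partial:\bigoplus_e\Z\Gamma\otimes E_e\to\bigoplus_v\Z\Gamma\otimes P_v,\qquad
\partial(g\otimes x)=g\gamma_e\otimes\iota_e^+x-g\otimes\iota_e^-x .
\]
After a choice of bases this is a matrix over $\Z\Gamma$. We call $S$ \emph{regular} if $\ex(S)=0$ and this matrix is regular, and then we write $\Delta(S)=\Delta(\partial)$.

\begin{lem}\label{lem:linear}
Every square matrix over $\Z\Gamma$ is equivalent to the boundary of a system on a faithfully labelled graph with no loops and with all degrees at most $3$.
\end{lem}

\begin{proof}
Fix a free basis of $\Gamma$. Write $A=\sum_{k\in K}A_kk$, where $K\ni1$ is a finite subtree of the Cayley graph with edges $\{k,sk\}$. Take one vertex $v$, with $P_v$ the sum of copies $\{[k,x]:x\in\Z^n\}$ of $\Z^n$ indexed by $k\in K$. For each basis element $s$ occurring in $K$, attach a loop labelled $s$. Its lattice is spanned by the $[k,x]$ with $k,sk\in K$, and
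\[
\iota^+[k,x]=[k,x],\qquad \iota^-[k,x]=[sk,x].
\]
Attach one more edge, labelled $1$, to $v$ from a new vertex carrying the zero lattice. Give it the lattice $\Z^n$ and the map $\iota^+x=\sum_k[k,xA_k]$. The loops impose the relations $1\otimes[sk,x]=s\otimes[k,x]$. Use them to eliminate the leaves of $K$ other than $1$, one at a time. This replaces $1\otimes[k,x]$ by $k\otimes[1,x]$ and leaves the matrix $A$.

Next, we may replace a vertex $v$ by two vertices carrying $P_v$ and distribute the half-edges at $v$ between them. We join the two vertices by an edge with label $1$, lattice $P_v$ and identity maps. This preserves faithfulness and the equivalence class of the boundary. Finitely many such moves remove all loops and all degrees greater than $3$.
\end{proof}

\begin{lem}\label{lem:triangular}
The boundary of a regular system is, in suitable bases, block triangular with diagonal blocks the boundaries of stable regular systems on the same graph.
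\end{lem}

\begin{proof}
By (D1), every subsystem of a regular system $S\neq0$ has nonnegative excess. So a minimal nonzero subsystem $S'$ of excess zero is stable. The boundary of $S$ is block triangular, and its diagonal blocks are the boundaries of $S'$ and $S/S'$. Both are regular by (D2). Now apply induction to $S/S'$.
\end{proof}

The work lies in the stable case.

\begin{thm}\label{thm:stable}
Let $S$ be a stable regular system on a faithfully labelled graph with no loops and with all degrees at most $3$. Then $\Delta(S)\ge1$. If $\Delta(S)\le1.001$, then the boundary of $S$ is equivalent to $1$ or to a cyclic block.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:stable}]
By Lemmas \ref{lem:linear} and \ref{lem:triangular}, $A$ is equivalent to a block triangular matrix whose diagonal blocks are boundaries of systems $S_i$ as in Theorem \ref{thm:stable}. We have $\prod_i\Delta(S_i)=\Delta(A)$ and every factor is at least $1$. So every factor is at most $1.001$. The equivalences given by Theorem \ref{thm:stable} can be applied block by block.
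\end{proof}

\section{Metrics}\label{sec:metrics}

A \emph{Euclidean lattice} is a lattice with an inner product on its real span. Its \emph{degree} $\deg$ is minus the logarithm of its covolume. Subgroups and torsion free quotients carry the induced norms.

Degree adds in short exact sequences. Passing to an overgroup of finite index adds the logarithm of the index. A bijective homomorphism of norm at most $1$ does not decrease degree. It follows that
\begin{equation}\label{eq:super}
\deg(L_1+L_2)+\deg(L_1\cap L_2)\ge\deg L_1+\deg L_2
\end{equation}
for subgroups $L_1,L_2$ of a Euclidean lattice.

For independent subspaces $U,U'$ with principal angles $\theta_i$, put
\[
I(U,U')=-\sum_i\log\sin\theta_i .
\]
This is the mutual information between the restrictions to $U$ and $U'$ of a standard Gaussian functional. It increases with each argument. If $L_1\cap L_2=0$, then $\deg(L_1+L_2)=\deg L_1+\deg L_2+I(L_1,L_2)$.

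Two inner products $m,m'$ on one space are diagonal in a common basis. Define $m\vee m'$ and $m\wedge m'$ by taking the larger and the smaller diagonal entries. Let $U$ be spanned by the basis vectors on which $m>m'$. Comparing the forms on $U$ and on the quotient by $U$ shows that
\begin{equation}\label{eq:major}
q\ge m\ \text{ and }\ q\ge m'\quad\Longrightarrow\quad\det q\ge\det(m\vee m').
\end{equation}

\begin{defn}
A \emph{metric} on a system consists of inner products $m_v$ on the $P_v$ and $q_e$ on the $E_e$ for which every $\iota_e^\pm$ has norm at most $1$. Its \emph{defect} is
\[
\delta=\sum_v\deg P_v-\sum_e\deg E_e .
\]
\end{defn}

We first bound the least defect by the determinant. For a Gaussian vector write $h(y)=\frac12\log\det\Cov(y)$, and define conditional entropy and mutual information from $h$ in the usual way.

\begin{lem}\label{lem:gauss}
Let $(y,y')$ be a nondegenerate Gaussian pair of functionals on a Euclidean space, with covariances $m$ and $m'$. If $\Cov(y-y')\le1$, then $\frac12\log\det(m\vee m')\le I(y;y')$.
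\end{lem}

\begin{proof}
Take $U$ as above, and use subscripts for restrictions. Then
\begin{align*}
\tfrac12\log\det(m\vee m')&=h(y')+h(y_U)-h(y'_U)\\
&=h(y')+h(y_U\mid y'_U)-h(y'_U\mid y_U).
\end{align*}
We have $h(y_U\mid y'_U)\le h(y_U-y'_U)\le0$. In the same way $h(y'_{U^\perp}\mid y'_U,y)\le0$, so
\[
h(y'_U\mid y_U)\ge h(y'_U\mid y)\ge h(y'\mid y).
\]
The first expression is therefore at most $h(y')-h(y'\mid y)=I(y;y')$.
\end{proof}

\begin{prop}\label{prop:metric}
Let $S$ be a regular system on a faithfully labelled graph, with all $\iota_e^\pm$ injective. For every $d>\log\Delta(S)$ there is a metric on $S$ with defect less than $d$.
\end{prop}

\begin{proof}
Choose bases of the lattices and declare them orthonormal. For $\varepsilon>0$ let $T=\varepsilon+\partial\partial^*$ and $G=T^{-1}$. These operators act on the Hilbert sum of the vertex spaces of $\tilde\cG$. Let $G_v$ be the block of $G$ at a vertex over $v$, and let $G_e$ be its block at the two ends of an edge over $e$. Let $(x_v)$ be the Gaussian field on $\tilde\cG$ with covariance $G$. With $d_v$ the degree of $v$, the Gaussian version of Bowen's functional is
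\begin{align*}
F&=\sum_vh(x_v)-\sum_eI(x_{e^-};x_{e^+})\\
&=\tfrac12\sum_e\log\det G_e-\tfrac12\sum_v(d_v-1)\log\det G_v .
\end{align*}
Here the sums run over $\cG$, and each term is evaluated at a lift to $\tilde\cG$.

We claim that $2F=\Tr\log G$. The operator $T$ couples only adjacent vertices, and $\tilde\cG$ is a forest. So Schur complementation gives
\[
G_v^{-1}=T_{vv}-\sum_{e\ni v}R_{e,v},
\]
where $R_{e,v}$ is the contribution of the branch beyond $e$. Likewise $G_e^{-1}$ has the same off-diagonal blocks as $T$, and its diagonal block at an end $v$ is $G_v^{-1}+R_{e,v}$. Hence
\[
T=\sum_eG_e^{-1}-\sum_v(d_v-1)G_v^{-1},
\]
with sums now over $\tilde\cG$. Differentiating in $\varepsilon$ gives
\[
2F'=\Tr(TG')=(\Tr\log G)'.
\]
As $\varepsilon\to\infty$ we have $\varepsilon G\to1$ in norm, so $2F-\Tr\log G\to0$. The claim follows.

Give $P_v$ the inner product $m_v=G_v$. Let $y^\pm$ be the pullback of $x_{e^\pm}$ to $E_e$, and let $q_e=\Cov(y^-)\vee\Cov(y^+)$. This defines a metric. The covariance of $y^+-y^-$ is a diagonal block of $\partial^*G\partial$, and $\partial^*G\partial\le1$. By Lemma \ref{lem:gauss},
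\[
\tfrac12\log\det q_e\le I(y^-;y^+)\le I(x_{e^-};x_{e^+}).
\]
The defect is thus at most $-F=\frac12\Tr\log(\varepsilon+\partial\partial^*)$. This tends to $\log\Delta(S)$ as $\varepsilon\downarrow0$.
\end{proof}

The next lemma shows that a stable system of small defect has no small endomorphisms at its vertices.

\begin{lem}\label{lem:slopes}
Let a stable system of lattices have a metric of defect $\delta$. Then $\delta\ge0$. After all the inner products are multiplied by a common constant, the following hold for every vertex $v$.
\begin{enumerate}
\item Every subgroup $K\le P_v$ has $\deg K\le\delta\rk K$.
\item Every torsion free quotient of $P_v$ has nonnegative degree.
\item Every nonzero endomorphism of $P_v$ has norm at least $\ee^{-\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
For a Euclidean lattice $P$ and real $\mu$, let $\psi_P(\mu)$ be the maximum of $\deg K-\mu\rk K$ over subgroups $K\le P$. By \eqref{eq:super} there is a largest maximizer $P^\mu$, and it is saturated. The function $\psi_P$ is convex and piecewise linear, with slope $-\rk P^\mu$ away from finitely many points. It equals $\deg P-\mu\rk P$ for very negative $\mu$, and it equals $0$ for large $\mu$.

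If $\phi:P\to Q$ has norm at most $\ee^{-s}$, then
\begin{equation}\label{eq:functorial}
\phi(P^\mu)\subset Q^{\mu+s}.
\end{equation}
To see this, rescale $Q$ so that $s=0$, and let $K=P^\mu\cap\phi^{-1}Q^\mu$. Then $\phi$ induces a bijection $P^\mu/K\to(Q^\mu+\phi P^\mu)/Q^\mu$ of norm at most $1$. Therefore
\[
\deg(Q^\mu+\phi P^\mu)-\deg Q^\mu\ge\deg P^\mu-\deg K\ge\mu\rk(P^\mu/K).
\]
So $Q^\mu+\phi P^\mu$ is a maximizer, which proves \eqref{eq:functorial}.

By \eqref{eq:functorial}, the groups $P_v^\mu$ and $E_e^\mu$ form a subsystem $S^\mu$ which decreases with $\mu$. The function $\sum_v\psi_{P_v}-\sum_e\psi_{E_e}$ equals $\delta$ for very negative $\mu$ and $0$ for large $\mu$. Hence
\[
\delta=\int_{-\infty}^\infty\ex(S^\mu)\,d\mu .
\]
By stability, the integrand is at least $1$ unless $S^\mu$ is $0$ or $S$. So $\delta\ge0$, and after rescaling we have $S^\mu=S$ for $\mu<0$ and $S^\mu=0$ for $\mu>\delta$. The second statement gives (1) and the first gives (2). Together with \eqref{eq:functorial} they give (3).
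\end{proof}

\section{A key lemma}\label{sec:key}

This section concerns a special class of systems and makes no use of labels.

\begin{defn}
A \emph{flow} is a system, of lattices or of real vector spaces, with the following two properties. Each vertex is the head of at most two edges and the tail of at most two edges. For each $v$, both maps
\begin{equation}\label{eq:flow}
\bigoplus_{e^+=v}E_e\longrightarrow P_v\longleftarrow\bigoplus_{e^-=v}E_e
\end{equation}
are isomorphisms.
\end{defn}

Missing edges are treated as edges carrying $0$. Thus $P_v$ has an \emph{incoming} and an \emph{outgoing} decomposition, each with two summands. Every subsystem of a flow has nonnegative excess. Those of excess zero are flows, as are the corresponding quotients, and we call them \emph{subflows}.

Given a metric, make the direct sums in \eqref{eq:flow} orthogonal. Let $\ee^{-\alpha_v}$ and $\ee^{-\beta_v}$ be the factors by which the two maps multiply volume. Then $\alpha_v,\beta_v\ge0$. For a flow of lattices the defect equals $\frac12\sum_v(\alpha_v+\beta_v)$, and for a real flow we take this as the definition. Let $\delta(D)$ be the infimum of the defects of metrics on a flow $D$. For a flow of lattices it depends only on the real span.

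A flow \emph{commutes} if, at every vertex, the projections of the incoming decomposition commute with those of the outgoing one. In that case $P_v$ is the direct sum of the groups $\iota_e^+E_e\cap\iota_f^-E_f$ with $e^+=v=f^-$. We then define the \emph{split flow} $D^{(1)}$. Its vertices are the edges $e$ of $D$, carrying $E_e$. It has an edge from $e$ to $f$ whenever $e^+=f^-$, carrying the intersection above. If $D^{(1)}$ commutes we define $D^{(2)}$, and so on.

Subflows and quotients of a commuting flow commute, and splitting is compatible with passing to them. A subflow of $D^{(1)}$ gives a subflow of $D$ by taking direct sums. So $D^{(1)}$ is stable whenever $D$ is.

Our goal is to bound the defect of $D^{(k)}$ independently of $k$.

\begin{lem}[Key lemma]\label{lem:key}
Let $D$ be a real flow with $\delta(D)\le0.006$. If $D^{(k)}$ is defined, then $\delta(D^{(k)})\le3.16\,\delta(D)$.
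\end{lem}

The proof needs three preliminary lemmas. The first is the addition formula.

\begin{lem}\label{lem:add}
If $D'$ is a subflow of a real flow $D$, then $\delta(D)=\delta(D')+\delta(D/D')$.
\end{lem}

\begin{proof}
A metric on $D$ induces metrics on $D'$ and $D/D'$. The volume factors of \eqref{eq:flow} multiply, so the defects add. This proves one inequality.

Conversely, take metrics on $D'$ and $D/D'$, and choose linear complements to $D'$. Each $\iota_e^\pm$ becomes block triangular; its off-diagonal block is the cocycle of the extension. Give each space the orthogonal sum of the two norms, after multiplying the norm on $D'$ by $\varepsilon$. The off-diagonal blocks then have norm $O(\varepsilon)$. Multiplying the edge norms by $1+O(\varepsilon)$ yields a metric on $D$. Its defect is the sum of the two given defects plus $O(\varepsilon)$.
\end{proof}

Let $m=(m_v)$ be inner products on the vertex spaces of a real flow. Let $a_v$ and $b_v$ be the values of $I$ on the incoming and outgoing decompositions of $P_v$. Let $\ee^{2s_{e,i}}$ be the eigenvalues of $m_{e^+}$ relative to $m_{e^-}$ on $E_e$. For real $t$ put
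\[
J(m)=\tfrac12\sum_v(a_v+b_v),\qquad
\delta_t(m)=J(m)+\tfrac12\sum_{e,i}|s_{e,i}-t| .
\]
By \eqref{eq:major}, $\delta(D)=\inf_m\delta_0(m)$. Call $m$ \emph{$t$-conformal} if $m_{e^+}=\ee^{2t}m_{e^-}$ on every $E_e$.

The next proof resembles the argument that the maximum defining a Bethe permanent is either interior or integral; compare \cite{WC10}.

\begin{lem}\label{lem:conformal}
Let $D$ be a stable real flow, $c=\delta(D)$ and $N=\sum_v\dim P_v$. There are a number $t$ and a $t$-conformal $m$ with
\[
J(m)\le1.05\,c,\qquad \tfrac12N|t|\le2.05\,c .
\]
\end{lem}

\begin{proof}
Comparing volumes in \eqref{eq:flow} gives $\sum_{e,i}s_{e,i}=\sum_v(a_v-b_v)+\kappa$, where $\kappa$ does not depend on $m$. Hence
\begin{equation}\label{eq:kappa}
\delta_t(m)\ge\tfrac12|\kappa-Nt|,
\end{equation}
and in particular $|\kappa|\le2c$. Put $\theta=1/100$. We minimize $\delta_t(m)+\theta t$ over $m$ and $t$.

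\emph{The minimum is attained.} Along a minimizing sequence, $t$ is bounded by \eqref{eq:kappa}. Hence so are all the $a_v$, $b_v$ and $s_{e,i}$. Thus $m_{e^+}$ and $m_{e^-}$ are uniformly comparable on $E_e$. Also $m_v$ is uniformly comparable to the orthogonal sum of its restrictions to the incoming summands. Multiply the $m_v$ by a common scalar and pass to a subsequence, so that they converge to semidefinite forms which are not all zero. By the two comparisons, the kernels of the limits form a subflow. It is proper, so it is zero, and the limit is a minimizer.

At a minimizer, $\delta_t(m)\le c+\theta N|t|$. By \eqref{eq:kappa},
\[
\tfrac12N|t|\le\delta_t(m)+c\le2c+\theta N|t|.
\]
This gives the bound on $t$, and then the bound on $J(m)\le\delta_t(m)$.

\emph{A minimizer is conformal.} Fix bases. By \eqref{eq:major}, our problem is equivalent to minimizing
\[
\tfrac12\sum_e\log\det q_e-\tfrac12\sum_v\log\det m_v+\theta t
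\]
subject to the constraints $q_e\ge m_e^-$ and $q_e\ge m_e^+$, where $m_e^\pm$ is the restriction of $\ee^{\mp t}m_{e^\pm}$ to $E_e$. Increasing every $q_e$ moves strictly inside all the constraints, so the Lagrange multiplier rule applies. It gives positive semidefinite forms $Y_e^\pm$ on $E_e^*$ with
\[
Y_e^++Y_e^-=q_e^{-1},\qquad Y_e^\pm(q_e-m_e^\pm)=0 .
\]
The endomorphism $W_e^\pm=Y_e^\pm q_e=Y_e^\pm m_e^\pm$ of $E_e$ is self-adjoint and nonnegative for $m_{e^\pm}$, and $W_e^++W_e^-=1$. Stationarity in $m_v$ and in $t$ gives
\begin{equation}\label{eq:kkt}
\sum_{(e,\pm):\,e^\pm=v}W_e^\pm\pi_e^\pm=1\ \text{ on }P_v,\qquad
\sum_e\tr W_e^-=\frac N2-\theta .
\end{equation}
Here we identify $E_e$ with its image in $P_v$, and $\pi_e^\pm$ is the orthogonal projection onto that image.

Let $E'_e$ be the sum of the eigenspaces of $W_e^-$ with eigenvalues in $(0,1)$. Since $N/2-\theta$ is not an integer, some $E'_e$ is nonzero. Let $P'_v$ be the span of the $E'_e$ at $v$.

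The terms in the first sum of \eqref{eq:kkt} are nonnegative operators. A vector fixed by one of them is therefore orthogonal to the ranges of all the others. It is also orthogonal to the space $E'_e$ of its own term. So the fixed spaces of the terms are mutually orthogonal, and $P'_v$ is the orthogonal complement of their sum. Taking traces,
\[
\dim P'_v=\sum_{(e,\pm):\,e^\pm=v}\tr\big(W_e^\pm|_{E'_e}\big).
\]
Summing over $v$ gives $\sum_v\dim P'_v=\sum_e\dim E'_e$. We have found a nonzero subflow, so $E'_e=E_e$ for all $e$. Then every $Y_e^\pm$ is invertible, and $m_e^-=q_e=m_e^+$.
\end{proof}

Splitting can increase $J$, but the increase is of second order and can be absorbed by the function
\[
\varphi(x)=x+4x^2 .
\]

\begin{lem}\label{lem:cells}
Let a Euclidean space be the direct sum of $X_{11},X_{12},X_{21},X_{22}$. Put
\begin{align*}
a&=I(X_{11}+X_{12},\,X_{21}+X_{22}),& a_j&=I(X_{1j},X_{2j}),\\
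b&=I(X_{11}+X_{21},\,X_{12}+X_{22}),& b_i&=I(X_{i1},X_{i2}).
\end{align*}
If $a+b\le1/24$, then $\varphi(a_1)+\varphi(a_2)+\varphi(b_1)+\varphi(b_2)\le\varphi(a)+\varphi(b)$.
\end{lem}

\begin{proof}
Choose an orthonormal basis of each summand. Together these span a parallelepiped of volume $\ee^{-\omega}$, where $\omega=a+b_1+b_2=b+a_1+a_2$. Let
\[
\sigma=a_1+a_2+b_1+b_2,\qquad \eta=\omega-\sigma,\qquad \chi=a_1a_2+b_1b_2 .
\]
Then $a=a_1+a_2+\eta$ and $b=b_1+b_2+\eta$. Since $a_j\le a$ and $b_i\le b$, we have $\sigma\le1/12$.

Order the summands cyclically as $X_{11},X_{12},X_{22},X_{21}$. Let $\pi_i$ be the orthogonal projection from the $i$-th summand to the next. The linear map equal to $1-\pi_i$ on the $i$-th summand has determinant $\det(1-\pi)$, where $\pi=\pi_4\pi_3\pi_2\pi_1$. Applying Hadamard's inequality in blocks to the image of the parallelepiped gives
\[
|\det(1-\pi)|\,\ee^{-\omega}\le\ee^{-\sigma}.
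\]
For two subspaces we have $\sum\cos^2\theta_i\le2I$. So the trace norm of $\pi$ is at most
\[
\prod_i\|\pi_i\|_{\rm HS}\le4\sqrt{a_1a_2b_1b_2}\le2\chi\le\tfrac13 .
\]
Since $\log(1-x)\ge-\frac32x$ on $[0,\frac13]$, it follows that $\eta\ge\log|\det(1-\pi)|\ge-3\chi$. The difference between the two sides of the desired inequality is
\[
8\chi+\eta(2+8\sigma)+8\eta^2\ \ge\ 8\chi-3\chi\cdot\tfrac83=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
The flow $D$ has a filtration by subflows with stable quotients, and splitting respects this filtration. By Lemma \ref{lem:add}, applied to $D$ and to $D^{(k)}$, we may assume that $D$ is stable. Take $c$, $N$, $t$ and $m$ as in Lemma \ref{lem:conformal}, and put
\[
\Psi(m)=\sum_v\big(\varphi(a_v)+\varphi(b_v)\big).
\]
With $J=J(m)\le0.0063$ we have $\Psi(m)\le2J+16J^2<1/24$.

Give the vertex $e$ of $D^{(1)}$ the restriction of $m_{e^-}$ to $E_e$. The resulting family $m^{(1)}$ is again $t$-conformal, and the total dimension is still $N$. The forms $m_{e^-}$ and $m_{e^+}$ are proportional on $E_e$, so they define the same angles. Hence the numbers entering $\Psi(m^{(1)})$ are exactly the numbers $a_1,a_2,b_1,b_2$ of Lemma \ref{lem:cells} at the vertices of $D$. That lemma gives $\Psi(m^{(1)})\le\Psi(m)$.

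By induction, $D^{(k)}$ has a $t$-conformal family $m^{(k)}$ with
\[
J(m^{(k)})\le\tfrac12\Psi(m)\le J+8J^2.
\]
Therefore
\[
\delta(D^{(k)})\le J+8J^2+\tfrac12N|t|\le3.1\,c+8.82\,c^2\le3.16\,c .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:stable}}\label{sec:proof}

We show that a system of small defect gives rise to a flow, and that this flow can be split indefinitely.

In the next two lemmas, $S$ is a stable system of lattices on a graph with no loops and with all degrees at most $3$. We assume that all $\iota_e^\pm$ are injective, and that $S$ has a metric of defect $\delta<0.001$, scaled as in Lemma \ref{lem:slopes}.

At a vertex $v$ write $P=P_v$. Let $E_1,E_2,E_3\le P$ be the images of the edge lattices, with the norms induced from $P$; a missing edge contributes $0$. Put
\[
\lambda_v=\deg P-\tfrac12\sum_{i=1}^3\deg E_i .
\]
The maps $\iota_e^\pm$ have norm at most $1$, so $\sum_v\lambda_v\le\delta$. The letters $i,j,k$ denote $1,2,3$ in some order.

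\begin{lem}\label{lem:switch}
At every vertex, $P=L_1\oplus L_2\oplus L_3$ and $E_i=L_j\oplus L_k$, where $L_k=E_i\cap E_j$.
\end{lem}

\begin{proof}
We first show that $E_j+E_k$ has finite index in $P$. Replace $P$ by the saturation $P'$ of $E_j+E_k$, and replace $E_i$ by $E_i\cap P'$. Since $E_i/(E_i\cap P')$ embeds in $P/P'$, this gives a subsystem of excess at most $0$. If that subsystem were zero, then $E_i$ would be the only nonzero edge lattice and would inject into the zero lattice at its other end, which is absurd. So the subsystem is $S$, and $P'=P$.

Let $\bar E_i$ be the saturation of $E_i$, and for now let $L_k=\bar E_i\cap\bar E_j$. Let $T=\bar E_1\cap\bar E_2\cap\bar E_3$, let $\Lambda$ be the saturation of $L_1+L_2+L_3$, and put
\[
C=P/\Lambda,\qquad B=\Lambda/T,\qquad B_i=(\bar E_i\cap\Lambda)/T .
\]
Over $\mathbb{Q}$, the space $B$ is the direct sum of the three spaces $L_k/T$, and $B_i$ is the sum of $L_j/T$ and $L_k/T$. Let $F_i$ be the image of $\bar E_i$ in $C$. From $\rk L_k=\rk E_i+\rk E_j-\rk P$ we get
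\[
\rk F_i=r_v,\qquad\rk C=2r_v,\qquad\text{where }\ r_v=2\rk P-\sum_i\rk E_i+\rk T .
\]
Any two of the $F_i$ span a subgroup of finite index in $C$, so they are independent. Writing $T_v$ for $T$, the condition $\ex(S)=0$ gives $\sum_vr_v=\sum_v\rk T_v$.

By \eqref{eq:super},
\begin{equation}\label{eq:two}
\begin{aligned}
\deg B+\deg(L_k/T)&\ge\deg B_i+\deg B_j,\\
\deg B&\ge\deg(L_k/T)+\deg B_k .
\end{aligned}
\end{equation}
So $\deg B\ge\frac12\sum_i\deg B_i$. Also $\deg P=\deg T+\deg B+\deg C$ and $\deg\bar E_i\le\deg T+\deg B_i+\deg F_i$. Hence
\begin{equation}\label{eq:lambda}
\lambda_v\ge\deg C-\tfrac12\sum_i\deg F_i-\tfrac12\deg T .
\end{equation}

Let $p_i$ be the orthogonal projection onto the real span of $F_i$. The operator $p_1+p_2+p_3$ has trace $3r_v$ on a space of dimension $2r_v$, so its square has trace at least $9r_v/2$. It follows that $\sum_{i<j}\tr p_ip_j\ge3r_v/4$. In other words, the squared cosines of the $3r_v$ principal angles have mean at least $1/4$. By convexity,
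\[
\sum_{i<j}I(F_i,F_j)\ge3r_v\log\frac2{\sqrt3}.
\]
Summing the inequalities $\deg C\ge\deg F_i+\deg F_j+I(F_i,F_j)$ gives
\[
3\deg C\ge2\sum_i\deg F_i+3r_v\log\frac2{\sqrt3}.
\]
By Lemma \ref{lem:slopes}, $\deg C\ge0$ and $\deg T\le\delta\rk T$. Since $\frac34\log(2/\sqrt3)>\frac1{10}$, inequality \eqref{eq:lambda} yields
\[
\lambda_v\ge\tfrac1{10}r_v-\tfrac12\delta\rk T_v .
\]
Summing over $v$ gives $\delta\ge(\frac1{10}-\frac\delta2)\sum_vr_v$. As $\delta<0.001$, all $r_v$ and all $T_v$ vanish.

Now $B=P$ and $B_i=\bar E_i$. Keeping track of indices in \eqref{eq:two}, we find
\[
2\lambda_v\ge\log[P:L_k\oplus\bar E_k]+\sum_i\log[\bar E_i:E_i].
\]
Thus every $\lambda_v$ is nonnegative, hence at most $\delta<\frac12\log2$, and all these indices are $1$. So $E_i=\bar E_i$ and $P=L_k\oplus E_k$. Intersecting the last equality with $E_i$, which contains $L_k$, gives $E_i=L_k\oplus L_j$. The lemma follows.
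\end{proof}

Lemma \ref{lem:switch} allows us to define a flow of lattices $D$. It has a vertex for each edge $e$ of $\cG$ and each direction of travel along $e$, carrying $E_e$. Its edges are the non-backtracking turns. The turn that enters $v$ along the $i$-th edge and leaves along the $j$-th carries $L_k=E_i\cap E_j$.

\begin{lem}\label{lem:double}
$\delta(D)\le6\delta$.
\end{lem}

\begin{proof}
Give each $L_k$ the form induced from its vertex, and give $E_e$ the form $m_{e^-}\wedge m_{e^+}$. This is a metric on $D$. By \eqref{eq:major},
\[
\det(m_{e^-}\wedge m_{e^+})\ge\det m_{e^-}\det m_{e^+}/\det q_e
\]
on $E_e$. So half the defect of this metric is at most
\[
\delta+\sum_v\Big(\sum_i\deg E_i-\deg P-\sum_i\deg L_i\Big).
\]
At a vertex $v$ let $I_k=I(L_i,L_j)$, let $\sigma=I_1+I_2+I_3$, and let $\omega=\deg P-\sum_i\deg L_i$. The term in parentheses is $\sigma-\omega$, while $\lambda_v=\omega-\sigma/2$. We have
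\[
\omega=I_k+I(L_i+L_j,L_k)\ge I_k+I_j .
\]
Averaging gives $\omega\ge2\sigma/3$, and hence $\sigma-\omega\le\sigma/3\le2\lambda_v$. Half the defect is therefore at most $3\delta$.
\end{proof}

\begin{lem}\label{lem:commute}
A stable flow of lattices $D'$ with $\delta(D')<0.019$ commutes.
\end{lem}

\begin{proof}
Choose a metric of defect less than $0.019$. At a vertex $v$ we have $a_v+b_v\le\alpha_v+\beta_v<0.038$. Let $\Pi$ and $\Pi'$ be projections belonging to the incoming and outgoing decompositions. They are endomorphisms of the lattice $P_v$.

Write $\Pi=p+u$ and $\Pi'=p'+u'$, where $p,p'$ are the orthogonal projections with the same ranges. Then $\|u\|$ is the cotangent of the smallest angle between the incoming summands, so $\|u\|^2\le\ee^{2a_v}-1$. Similarly $\|u'\|^2\le\ee^{2b_v}-1$. Hence
\[
\|u\|^2+\|u'\|^2\le\ee^{0.076}-1<0.079,\qquad\|u\|+\|u'\|<0.398 .
\]
Two orthogonal projections satisfy $\|[p,p']\|\le\frac12$, and $\|[p,x]\|\le\|x\|$ for every operator $x$. Therefore
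\[
\|[\Pi,\Pi']\|\le\tfrac12+\|u\|+\|u'\|+2\|u\|\|u'\|<0.977<\ee^{-0.019}.
\]
By Lemma \ref{lem:slopes}(3), the commutator is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Suppose first that some $\iota_e^\pm$ kills a primitive vector $x$. Let $y$ be the image of $x$ at the other end of $e$. Then $\Z x$ and the saturation of $\Z y$ form a nonzero subsystem of excess at most $0$, which must be $S$. So the boundary is a nonzero integer multiple of a group element, and the theorem is immediate.

Now assume that all $\iota_e^\pm$ are injective. Proposition \ref{prop:metric} and Lemma \ref{lem:slopes} give $\Delta(S)\ge1$. Suppose $\Delta(S)\le1.001$. Since $\log1.001<0.001$, there is a metric of defect less than $0.001$. Lemmas \ref{lem:switch} and \ref{lem:double} give a flow $D$ with $\delta(D)<0.006$.

Let $D_0$ be a minimal nonzero subflow of lattices in $D$. It is stable, and $\delta(D_0)<0.006$ by Lemma \ref{lem:add}. If $D_0^{(k)}$ is defined, then it is stable, and $\delta(D_0^{(k)})<0.019$ by Lemma \ref{lem:key}. So it commutes by Lemma \ref{lem:commute}. Thus $D_0^{(k)}$ is defined for every $k$.

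Let $n_k$ be the number of vertices of $D_0^{(k)}$ with nonzero lattice. Then $n_{k+1}$ counts the edges of $D_0^{(k)}$ with nonzero lattice, so $n_{k+1}\ge n_k$. Splitting preserves the total rank, so the sequence is bounded, and $n_{k+1}=n_k$ for some $k$. For this $k$, every nonzero vertex has exactly one nonzero incoming edge and one nonzero outgoing edge. So $D_0^{(k)}$ contains a cycle of nonzero lattices along which all the maps are isomorphisms.

Undoing the splittings, we obtain a periodic non-backtracking path $(\xi_j)_{j\in\Z}$ in $\cG$ and a nonzero sequence $x_j\in E_{\xi_j}$ in which consecutive terms have the same image at the vertex between them. Let $\ell$ be the least period of the path. Let $V_j\le E_{\xi_j}$ be the group of $j$-th terms of all such sequences. By Lemma \ref{lem:switch} it is saturated. The maps $x_j\mapsto x_{j+1}$ are isomorphisms $V_j\to V_{j+1}$, and $V_{j+\ell}=V_j$. Going once around the path defines an automorphism $g$ of $V_0$.

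We claim that, in each $E_e$, the groups $V_j$ for the positions $j\bmod\ell$ on $e$ have a direct and saturated sum. Projection onto the common summand in Lemma \ref{lem:switch} gives a homomorphism $E_{\xi_j}\to E_{\xi_{j+1}}$. Let $\rho_j$ be the composite of $\ell$ of these, starting at position $j$. It is an endomorphism of $E_{\xi_j}$ which restricts to an automorphism of $V_j$.

Let $i$ be another position on the same edge, and read the path from position $i$ in the direction of $\xi_j$. The result is $\ell$-periodic, and it differs from the path read from position $j$. When the directions at $i$ and $j$ agree, this is because $\ell$ is minimal. When they are opposite, it is because a non-backtracking path is not a shift of its own reversal. So the two paths separate within $\ell$ steps, and $\rho_j$ kills $V_i$. Applying the maps $\rho_j$ to a rational combination of elements of the $V_j$ now proves the claim. Since $P_v=L_1\oplus L_2\oplus L_3$, the same statement holds in each vertex lattice.

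These direct sums form a nonzero subsystem of excess zero, so they exhaust $S$. The boundary of $S$ is then a cyclic array of $\ell$ pairs of invertible blocks. Eliminating all but one of them shows that it is equivalent to $1-gw$, where $w$ is the product of the labels along one period. Because $\tilde\cG$ is a forest, $w\ne1$.
\end{proof}

\section{Examples}\label{sec:examples}

In this section $a$ and $b$ are distinct elements of a free basis of $\Gamma$.

\subsection{An unconditional test}

Suppose $\Gamma$ has rank $r<\infty$, and let $\bar A$ be the image of $A$ over $\Z[\Z^r]$. Equivalence changes $\det\bar A$ only by a sign and a monomial. So Theorem \ref{thm:main} has the following consequence.

\begin{cor}\label{cor:abelian}
Let $A$ be regular. Suppose that $\det\bar A$ is not, up to a sign and a monomial, a product of one-variable polynomials evaluated at monomials. Then $\Delta(A)>1.001$.
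\end{cor}

This applies whenever $\det\bar A\neq0$ and its Newton polytope is not a zonotope. It also applies to $Q(a)-bP(a)$, where $P,Q\in\Z[z]$ are nonzero and $P/Q$ is not a constant multiple of a power of $z$. Here $P$ and $Q$ may be products of cyclotomic polynomials of any degree.

\subsection{Ben Aribi's example}

Take two vertices joined by three edges labelled $1,a^{-1},b^{-1}$, each carrying $\Z$. At the tail, map each edge by the identity to $\Z$. At the head, map the edges to the three standard generators of $\Z^3/\Z(1,1,1)$. The boundary of this system is equivalent to $1+a+b$.

Give all the generators length one, so that the rank two lattice is hexagonal. This metric has defect $\log(2/\sqrt3)$, which equals $\log\Delta(1+a+b)$ by \cite{BA22}. The Newton polygon is a triangle, so the triangular form in Theorem \ref{thm:main} does not exist for this matrix. Hence $1.001$ cannot be replaced by $2/\sqrt3$. We do not know whether it can be replaced by every smaller number.

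\subsection{Algebraic actions of small entropy}

Let $\Gamma$ be countable and let $A\in M_n(\Z\Gamma)$ be regular. Let $X_A$ be the Pontryagin dual of $\Z\Gamma^n/\Z\Gamma^nA$. Hayes \cite{Ha16} proved that the action of $\Gamma$ on $X_A$ with Haar measure has sofic entropy $\log\Delta(A)$ for every sofic approximation.

Suppose this entropy is at most $\log1.001$. By Theorem \ref{thm:main}, $X_A$ has a finite chain of closed invariant subgroups in which each successive quotient is coinduced from an automorphism of a finite-dimensional torus, along an infinite cyclic subgroup of $\Gamma$. The entropy of $X_A$ is the sum of the entropies of these automorphisms. It is zero exactly when all their eigenvalues are roots of unity. In particular, the actions $X_A$ of a free group have arbitrarily small positive entropy if and only if toral automorphisms do.

\end{document}
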